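# Order of the Transition in the Ginzburg-Landau Model: Jacobian Threshold and Power Law Bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** The complex Ginzburg-Landau (GL) model on a lattice of dimension $d\ge3$ is treated without approximation, with radial measure $R^\kappa dR$. The true Jacobian, $\kappa=1$, is an exact threshold. For every $0\le\kappa<1$ there is a first order transition at high superfluid density, and we obtain the constant in the criterion as $\kappa\to1$. For $\kappa\ge1$ the order parameter and the mean square amplitude are Hölder continuous at every coupling. In particular, the order parameter of the three dimensional GL model vanishes at the transition at least as fast as a power law.

pacs: 05.70.Fh, 05.50.+q, 64.60.-i

---

The complex GL field $\psi=Re^{i\phi}$ is the standard description of superfluid order. When the amplitude $R$ is stiff, the model reduces to the XY model. When it is soft, vortex cores become cheap, and one may ask whether this changes the order of the transition. Universality cannot decide the question, since it presupposes that the transition is continuous.

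Curty and Beck [1] separated phase and amplitude variationally. They predicted a jump of $\langle R^2\rangle$ for $\sigma T_c/V_0\lesssim9.9$ in $d=3$, where $\sigma$ measures the stiffness of the amplitude and $V_0$ that of the phase. Early simulations seemed to agree [2]. Bittner and Janke [3,4] reproduced those data by omitting the Jacobian $R$, and saw no jump when it was kept. With the interpolating measure $R^\kappa dR$ they found numerically a first order region at small $\sigma$ and small $\kappa$.

The rigorous results mainly concern real fields. The transition is continuous for the Ising model [5] and for the one-component $\varphi^4$ model [6]. A power law upper bound on the magnetisation of the three dimensional Ising model was obtained only recently, by Pei [7], and has been sharpened to scaling relations [8]. For planar spins, uniqueness results are known when the magnetisation vanishes or the free energy is differentiable [9]. Even continuity of the XY transition in $d\ge3$ is listed as open in [10], and we know of no power law upper bound for a two-component nearest neighbour model in $d=3$. Symmetry alone cannot give one, because sufficiently nonlinear XY interactions have first order transitions [11].

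In this letter we determine for which $\kappa$ a criterion of the Curty-Beck form holds, and we prove power law bounds on the order parameter in all the remaining cases.

We work on the periodic lattice of even side $N$ in dimension $d\ge3$, with
$$H=k_BV_0\Big[\sigma\sum_x\big(tR_x^2+\tfrac12R_x^4\big)+\tfrac12\sum_{\langle xy\rangle}|\psi_x-\psi_y|^2\Big],\qquad t=T/T_0-1 .$$
The gradient term is kept in full, without the replacement $R_xR_y\approx R_x^2$ made in [1]. We absorb a factor $(V_0/T)^{1/2}$ into $\psi=X+iY$ and add a field $0<h\le1$. In polar coordinates,
$$Z=\int\prod_xR_x^\kappa\,dR_x\,d\phi_x\;\exp\Big[-\tfrac12\sum_{\langle xy\rangle}|\psi_x-\psi_y|^2-\sum_x\big(aR_x^2+\lambda R_x^4-hX_x\big)\Big],\tag{1}$$
with $a=\sigma t$ and $\lambda=\sigma T/2V_0$. The GL model proper is $\kappa=1$. We set
$$M(T,h)=\limsup_{N\to\infty}\langle X_0\rangle,\qquad \rho(T,h)=\limsup_{N\to\infty}\langle R_0^2\rangle ,$$
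and define the values at $h=0$ by $h\downarrow0$. Let $\Gamma$ be the inverse of minus the Laplacian of $\mathbb Z^d$, and let $\Gamma_0=\Gamma(0,0)$.

**Theorem 1.** *Let $0\le\kappa<1$.*

*(i) There is $c>0$, depending only on $d$, such that if*
$$\sigma T_0/V_0\le c\,(1-\kappa),\tag{2}$$
*then $M(T,0)$ and $\rho(T,0)$ jump at a common temperature $T_*\in(0,T_0]$.*

*(ii) Any $c<1/(16\Gamma_0^2)$ can be used in (2) if $\kappa$ is close enough to 1.*

For $d=3$, Watson's value $\Gamma_0=0.2527\ldots$ gives $1/(16\Gamma_0^2)\approx0.98$.

**Theorem 2.** *Let $\kappa\ge1$ and let $\sigma,V_0,T_0>0$ be arbitrary. On compact sets of $T>0$, $0\le h\le1$, the functions $M$ and $\rho$ are Hölder continuous with exponent $1/35$, and $M(T,h)-M(T,0)\le Ch^{1/34}$. In particular, at the ordering temperature $T_c=\sup\{T:M(T,0)>0\}$,*
$$M(T_c,h)\le Ch^{1/34},\qquad M(T,0)\le C\,(T_c-T)^{1/35}\quad(T\uparrow T_c).\tag{3}$$

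Both proofs start from an exact separation of phase and amplitude, valid for all $\kappa\ge0$. Monotonicity is always meant in the weak sense.

For fixed amplitudes the phases form an XY model with couplings $R_xR_y$, fields $hR_x$ and partition function $\mathcal Z(R)$. Ginibre's inequalities [13] say that the functions $\cos(p\cdot\phi)$, with $p$ an integer vector, have nonnegative means and covariances. Hence their means $c_p(R)$ increase with $R$ and $h$. Moreover $\log\mathcal Z$ is increasing, with nonnegative mixed derivatives in $(R,h)$. This has three consequences.

(a) The law of the amplitudes satisfies the FKG inequality [14]: increasing functions are positively correlated. This remains true after multiplication by positive one-site factors. For $h>h'$ the ratio of the two amplitude densities is increasing, so the two laws can be coupled with $R\ge R'$.

(b) Given $R$, a monomial $F$ in $\psi,\bar\psi$ has mean equal to a product of amplitudes times some $c_p(R)$. Thus $\langle F\rangle$ is nonnegative and increases with $h$. It decreases when the weight is multiplied by a decreasing function of $R$. In particular $M$ and $\rho$ decrease with $T$.

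(c) The amplitudes stochastically dominate independent variables with density proportional to $R^\kappa e^{-(d+a)R^2-\lambda R^4}$.

Integration by parts in $R_0$ gives, for $n\ge0$,
$$4\lambda\langle R_0^{n+4}\rangle+2(d+a)\langle R_0^{n+2}\rangle=(n+\kappa+1)\langle R_0^n\rangle+\sum_{y\sim0}\langle R_0^n\bar\psi_0\psi_y\rangle+h\langle R_0^nX_0\rangle.\tag{4}$$
By Hölder's inequality, all moments of $R_0$ are therefore bounded, uniformly in $N$ and $h$ and locally uniformly in $T$.

Let $\Psi$ be the spatial average of $\psi$. The infrared bound [15] holds for any one-site weight and states that, for real $f$,
$$\mathrm{Var}\Big(\sum_xf_xX_x\Big)\le(f,\Gamma_Nf)+\Big(\sum_xf_x\Big)^2\mathrm{Var}(\mathrm{Re}\,\Psi),\tag{5}$$
and likewise for $Y$ and $\mathrm{Im}\,\Psi$. Here $\Gamma_N$ is the periodic Green function without zero mode, which converges pointwise to $\Gamma$. Finally, a global rotation of the phases gives the Ward identity
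$$\sum_y\langle Y_0Y_y\rangle=\langle X_0\rangle/h.\tag{6}$$

**Proof of Theorem 1.** We follow the idea of Biskup and Chayes [12]: a variational inequality and the infrared bound together forbid certain values of the order parameter. For $T\le T_0$ put
$$\eta=\frac{1-\kappa}2,\qquad b=-\frac a\eta\ge0,\qquad u=\frac\lambda\eta=\frac{\sigma T}{(1-\kappa)V_0},\qquad g=2\Gamma_0 .$$
Condition (2) gives $u\le c$. We may assume $u\le1/(4g^2)$, and the constants $C$ in this proof then depend only on $d$. Relative to the flat measure $d^2\psi$, the one-site potential is $\eta W-hX$, with
$$W(\psi)=\log R^2-bR^2+uR^4 .$$

Take as **trial measure** the one in which $\psi-\Psi$ is the massless gaussian field and $\Psi$ is independent, with density $e^{-|\Psi|^2}/\pi$. The density of (1) relative to it is $\exp[|\Psi|^2-\sum_x(\eta W-hX)]/Z_1$. Relative entropy is nonnegative, so
$$N^d\langle\eta W-hX\rangle\le\langle|\Psi|^2\rangle-\log Z_1 .$$
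We bound $Z_1$ from below by Jensen's inequality at fixed $\Psi$, restricting $\Psi$ to a small disc around any given $m$. This yields
$$\limsup_{N\to\infty}\,\langle\eta W-hX\rangle\le\eta\overline W(m)-h\,\mathrm{Re}\,m .$$
Here $\overline W(m)$ is the mean of $W(m+\zeta)$, and $\zeta$ is a centred circular complex gaussian with mean square $g$. With $x=|m|^2/g$,
$$\overline W=\text{const}+\int_0^x\frac{1-e^{-s}}s\,ds-bg(1+x)+ug^2(x^2+4x+2),\tag{7}$$
where the constant depends only on $g$. The integral term follows from $\nabla^2\log|m|^2=4\pi\delta(m)$.

We have $\mathrm{Var}(\mathrm{Re}\,\Psi)=N^{-d}\partial_h\langle X_0\rangle$, whose integral over $h$ is summable in $N$. Together with (6), this shows that $\mathrm{Var}\,\Psi\to0$ for almost every $h$. For such $h$, let $N\to\infty$ along a subsequence realising $M(T,h)$, and then let $h\downarrow0$. Denote a limit point of the states by $E$, and write $M=M(T,0)$ and $\rho_0=ER_0^2$. Then $E\psi_0=M$, the bound (5) holds with $(f,\Gamma f)$ on the right, and
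$$M^2\le\rho_0\le\rho(T,0)\le M^2+g,\qquad EW\le\min_m\overline W(m).\tag{8}$$
The logarithm passes to the limit because the mean of $R_0^{-1/2}$ is at most $C$, by (c).

The same bound controls the negative part of $\log R_0^2$. By Chebyshev's inequality, $R_0\ge M/2$ with probability at least $1-4g/M^2$. Hence $E\log R_0^2\ge\log(1+M^2)-C$. Testing (8) with $m=0$, and then with $|m|^2=2\rho_0$, we get
$$\log(1+M^2)\le C+b\rho_0,\qquad b\rho_0+uER_0^4\le C+Cu(1+M^2)^2.\tag{9}$$

Choose $K>g$ large, depending only on $d$. If $u\le K^{-2}$, the inequalities (9) exclude $M^2\in[K,2K]$. At $T=T_0$ we have $b=0$, so $M^2<K$. As $T\to0$ we have $b\to\sigma/\eta$ and $u\to0$, so $\min\overline W\to-\infty$. Since $EW\ge-C-b\rho_0$, it follows from (8) that $M\to\infty$. The monotone function $M^2$ therefore jumps across $[K,2K]$. By (8), $\rho$ jumps at the same temperature. This proves (i).

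For (ii), consider any sequence of parameters with $\eta\to0$ along which $M$ is bounded. By (c), $\rho_0$ is bounded below, so (9) bounds $b$ and $uER_0^4$. Pass to a subsequence along which $b$ and $u$ converge and $M\to m$. For $\kappa\ge1/2$, (c) also bounds $ER_0^{-1}$. Thus $E|\nabla W|$ is bounded.

Let $F=\exp\big(ik_1(X_0-M)+ik_2Y_0\big)$. For finitely supported $f$, integration by parts in the direction $f$ gives
$$E\Big[F\sum_x(-\nabla^2f)_x(X_x-M)\Big]=ik_1f_0\,EF+O\Big(\eta\sum_x|f_x|\Big).$$
By (5), the sum on the left differs from $X_0-M$, in $L^2$, by at most the Dirichlet norm of $f-\Gamma(0,\cdot)$. For $d\ge3$ this norm can be made arbitrarily small, and then $f_0\to\Gamma_0$. The same argument applies to $Y$. Every limit of the characteristic functions $EF$ thus solves $\nabla\chi=-\Gamma_0k\chi$, so $\psi_0$ converges in law to $m+\zeta$.

Fatou's lemma and (8) now give $\rho_0\to m^2+g$. They also give $\overline W(m)\le\liminf EW\le\min\overline W$. So $m$ minimises (7) at the limiting parameters. But
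$$\frac{d^2\overline W}{dx^2}=2ug^2-\int_0^1se^{-sx}\,ds.\tag{10}$$
If $c<1/(4g^2)=1/(16\Gamma_0^2)$, this is negative on some interval $[0,3x_0]$, for all $u\le c$. No interior point of that interval is a minimiser.

For small $\eta$, the values $M^2/g\in[x_0,2x_0]$ are therefore excluded. At $T=T_0$ the function (7) is strictly increasing, so $M^2/g<x_0$. As before $M\to\infty$ when $T\to0$, so $M$ jumps across the excluded interval. Finally, $\rho=M^2+g-o(1)$ when $M$ is bounded, and $M^2\le\rho\le M^2+g$ in all cases. Hence $\rho$ jumps as well. ∎

The constant in (ii) is sharp in the following sense. Let $u\ge1/(4g^2)$, with $b$ and $u$ bounded. Then (8) bounds $M$, and (10) shows that the minimiser of (7) is unique. The same argument shows that any jump in this range tends to zero as $\kappa\to1$.

The domain (2) closes at $\kappa=1$. Could a jump of some other origin remain for the true Jacobian? A variational bound cannot exclude a small one, so a different method is needed.

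**Proof of Theorem 2.** We compare the fields $h$ and $h'=h/2$, and a prime refers to $h'$. We first show that the two states have almost the same $\langle R^2\rangle$. We then deduce that they have almost the same order parameter. A passage from a local density to the magnetisation also occurs in [7], where it rests on Ising random currents.

Until the last step $N$ is finite and large depending on $h$, and $M=\langle X_0\rangle$. Constants are independent of $N$ and $h$, and locally uniform in $T$.

*Step 1: random walks.* We use the representation of Brydges, Fröhlich and Spencer [16]. Relative to the flat measure, the weight in (1) is
$$\exp\Big[\sum_{\langle xy\rangle}\mathrm{Re}\,\bar\psi_x\psi_y+h\sum_xX_x\Big]\prod_xv(R_x^2),\qquad v(s)=s^{(\kappa-1)/2}e^{-(d+a)s-\lambda s^2}.$$
For $\ell_x\ge0$ put
$$f_\ell=\prod_x\frac{v(R_x^2+2\ell_x)}{v(R_x^2)},\qquad\langle F\rangle_\ell=\frac{\langle Ff_\ell\rangle}{\langle f_\ell\rangle}.$$
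Because $\kappa\ge1$,
$$f_\ell\,\exp\Big(4\lambda\sum_x\ell_xR_x^2\Big)\ \text{ is decreasing in }R.\tag{11}$$
By (b), $0\le\langle F\rangle_\ell\le\langle F\rangle$ for every monomial $F$.

We write $\bar\psi\,v(R^2)=-2\partial_\psi\int_0^\infty v(R^2+2s)\,ds$, integrate by parts and iterate. For polynomials $F$ this gives
$$\langle\bar\psi_xF\rangle=\sum_y\int\mu_{xy}(d\ell)\,\Big\langle hF+2\frac{\partial F}{\partial\psi_y}\Big\rangle_\ell,\qquad
\mu_{xy}(d\ell)=\langle f_\ell\rangle\sum_{\omega:x\to y}\prod_{z\in\omega}\frac{\ell_z^{\,n_z-1}d\ell_z}{(n_z-1)!}.\tag{12}$$
Here $\omega$ is a nearest neighbour walk, $n_z$ is its number of visits to $z$, and $\ell=0$ off $\omega$. The remainder after $n$ iterations is at most
$$C_N(2d)^n\int_0^\infty\frac{s^{n-1}}{(n-1)!}\,e^{C_Ns-4\lambda s^2/N^d}ds ,$$
which tends to zero.

Let $\tau_{xy}$ be the mass of $\mu_{xy}$. The choices $F=Y_y$ and $F=1$ give $\tau_{xy}=\langle Y_xY_y\rangle$ and $h\sum_y\tau_{xy}=M$. Formula (12) also holds in the state $\langle\cdot\rangle_\ell$, with $\langle f_{\ell+\ell'}\rangle/\langle f_\ell\rangle$ as the weight of the new local times $\ell'$. We call the corresponding masses $\tau^\ell_{xy}$.

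By (5) and (6), every set $B$ contained in a box of size depending only on $h$ satisfies, in both states,
$$\sum_{x,y\in B}\tau_{xy}\le C\sum_{x,y\in B}(1+|x-y|)^{2-d}.\tag{13}$$

For monomials, (12) implies
$$\langle\bar\psi_xF\rangle\le M\langle F\rangle+2\sum_y\tau_{xy}\langle\partial F/\partial\psi_y\rangle.\tag{14}$$
Put $G_{xy}=\langle\bar\psi_x\psi_y\rangle$. The Ginibre and FKG inequalities give $\langle X_xX_y\rangle\ge M^2$. Combining this with repeated use of (14), we get
$$M^2+\tau_{xy}\le G_{xy}\le M^2+2\tau_{xy},\tag{15}$$
$$\langle\bar\psi_x\bar\psi_z\psi_y^2\rangle\le M^4+4M^2\tau_{zy}+4\tau_{xy}G_{zy}\le9\,G_{xy}G_{zy}.\tag{16}$$

For $F=R_z^2$ or $F=R_z^4$ we also have
$$0\le\mathrm{Cov}(X_x,F)\le C\tau_{xz},\qquad0\le\mathrm{Cov}(R_x^2,F)\le C\tau_{xz}.\tag{17}$$
Positivity follows from FKG. The first upper bound is (14), with $C=2M$ when $F=R_z^2$. For the second, apply (12) to $\psi_xF$:
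$$\langle R_x^2F\rangle\le2\tau_{xx}\langle F\rangle+C\tau_{xz}+h\sum_y\int\mu_{xy}(d\ell)\langle\psi_xF\rangle_\ell .$$
Formula (12) in the state $\langle\cdot\rangle_\ell$ gives $\langle\psi_xF\rangle_\ell\le\langle\psi_x\rangle_\ell\langle F\rangle+C\tau^\ell_{xz}$. The terms proportional to $\langle F\rangle$ add up to $\langle R_x^2\rangle\langle F\rangle$, by (12) applied to $\psi_x$. In the remaining term we exchange the two walks:
$$h\sum_y\int\mu_{xy}(d\ell)\,\tau^\ell_{xz}=\int\mu_{xz}(d\ell)\,h\sum_y\tau^\ell_{xy}=\int\mu_{xz}(d\ell)\langle X_x\rangle_\ell\le M\tau_{xz}.$$
This proves (17).

*Step 2: the amplitudes of the two states are close.* We claim that
$$\Delta:=\langle R_0^2\rangle-\langle R_0^2\rangle'\le C\,\Theta\,\sqrt{\log(2/h)},\qquad\Theta:=(h/M)^{1/4}.\tag{18}$$
The reason is that a larger amplitude suppresses long walks, whereas the Ward identity fixes their total weight.

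The walks starting at the origin have total mass $M/h$. By (13), positivity and translation invariance, those ending in $[-L,L]^d$ have mass at most $C_1L^2$. Take $L=\lfloor(M/4C_1h)^{1/2}\rfloor$. We may assume that $L$ exceeds a large constant, since otherwise (18) is trivial.

At least three quarters of the mass is then carried by walks which end outside the box. For such a walk and $1\le k\le L$, let $z_k$ be its first site with $|z|_\infty=k$.

Given $\omega$ and the other local times, the local time at a visited site $z$ has density proportional to $\ell_z^{n_z-1}\langle f_\ell\rangle$. For $\ell_z\le1$, Jensen's inequality gives
$$\langle f_{\ell+\delta_z}\rangle/\langle f_\ell\rangle\ge\exp\big(-C-4\lambda\langle R_z^2\rangle_\ell\big)\ge1/C .$$
So $\ell_z\ge1$ with conditional probability at least some constant $q>0$. The size of
$$B=\{z_k:\ell_{z_k}\ge1\}$$
therefore dominates a binomial variable with parameters $(L,q)$. Consequently the pairs $(\omega,\ell)$ with $|B|\ge qL/2$ have mass at least $M/2h$.

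In the field $h'$, all walks together have mass $M'/h'\le2M/h$. Hence there is a pair with
$$|B|\ge qL/2,\qquad\langle f_\ell\rangle\ge\tfrac14\langle f_\ell\rangle'.\tag{19}$$

Fix this pair and let $Q=4\lambda\sum_{z\in B}R_z^2$. Its means in the two states differ by $\delta=4\lambda|B|\Delta$. Since $|z_j-z_k|\ge|j-k|$, the bounds (13) and (17) show that both variances are at most $s^2:=C|B|\log L$. We take $C$ large enough that $s\ge1$. Define
$$\tilde f=\min\big\{1,\ \exp(\langle Q\rangle'+\delta/3-Q)\big\}.$$

By (11), $\tilde f/f_\ell$ is increasing in $R$. So is the ratio of the amplitude densities at $h$ and $h'$. The FKG inequality for these two functions, in the state $\langle\cdot\rangle'_\ell$, reads
$$\frac{\langle f_\ell\rangle}{\langle f_\ell\rangle'}\le\frac{\langle\tilde f\rangle}{\langle\tilde f\rangle'}.$$
If $\delta\ge30s$, Chebyshev's inequality gives $\langle\tilde f\rangle'\ge0.99$ and $\langle\tilde f\rangle\le0.01+e^{-10}$. This contradicts (19). Therefore $\delta<30s$, so $\Delta\le C(\log L/L)^{1/2}$, which is (18).

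*Step 3: the bond energy controls the phase correlations.* Let $A_{xy}=\langle\cos(\phi_x-\phi_y)\rangle$. For neighbours $x,z$ let $\Delta_1=G_{xz}-G'_{xz}$, which is the same on every bond. We claim that, for every site $y$,
$$\big(A_{yz}A'_{yx}-A_{yx}A'_{yz}\big)^2\le C\,\Delta_1\,G_{yx}G_{yz}.\tag{20}$$
We apply the Cauchy-Schwarz inequality to Ginibre's duplicated system. The same device is used for gaussians on lattices by Regev and Stephens-Davidowitz, and quadratic inequalities for rotators go back to Dunlop and Newman [17].

Take independent fields $\psi$ and $\psi'$ from the two states, and substitute
$$\phi=\alpha-\gamma,\qquad\phi'=\alpha+\gamma,\qquad R=S+D,\qquad R'=S-D .$$
The map $(\alpha,\gamma)\mapsto(\phi,\phi')$ preserves the uniform measure. With $\alpha_{ij}=\alpha_i-\alpha_j$ and $h_\pm=h\pm h'\ge0$, the phase dependent terms of the two exponents add up to
$$2\sum_{\langle ij\rangle}\big[(S_iS_j+D_iD_j)\cos\alpha_{ij}\cos\gamma_{ij}+(S_iD_j+D_iS_j)\sin\alpha_{ij}\sin\gamma_{ij}\big]$$
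$$+\sum_i\big[(h_+S_i+h_-D_i)\cos\alpha_i\cos\gamma_i+(h_-S_i+h_+D_i)\sin\alpha_i\sin\gamma_i\big].$$
The rest of the weight is even in each $D_i$.

Expand the exponential and integrate over $D$. Only even powers of the $D_i$ survive. So there are real functions $\Phi_n$ and positive measures $\pi_n(dS)$ such that, for $w(S)\ge0$,
$$\mathcal B_w(F_1,F_2):=\langle w(S)F_1(\alpha)F_2(\gamma)\rangle=\sum_n\int w\,d\pi_n\int F_1\Phi_n\,d\alpha\int F_2\Phi_n\,d\alpha .$$
A representation of the same form holds when a monomial in $D$ is inserted. By Cauchy-Schwarz,
$$\mathcal B_1(F_1,F_2)^2\le\mathcal B_w(F_1,F_1)\,\mathcal B_{1/w}(F_2,F_2).$$

We choose
$$w=S_xS_z,\qquad F_1=\sin\alpha_{xz},\qquad F_2=\sin(p\cdot\alpha),\qquad p=2\delta_y-\delta_x-\delta_z .$$
The product formula for sines, independence, and the symmetry $\phi\to-\phi$ give
$$2\mathcal B_1(F_1,F_2)=A_{yz}A'_{yx}-A_{yx}A'_{yz}.$$
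Next,
$$\Delta_1=2\big\langle(S_xS_z+D_xD_z)\sin\alpha_{xz}\sin\gamma_{xz}+(S_xD_z+D_xS_z)\cos\alpha_{xz}\cos\gamma_{xz}\big\rangle .$$
All four terms are nonnegative, so $2\mathcal B_w(F_1,F_1)\le\Delta_1$. Lastly, since $c_p\ge0$ and $S\ge R/2$,
$$2\mathcal B_{1/w}(F_2,F_2)=\Big\langle\frac{\cos p\cdot\phi-\cos p\cdot\phi'}{S_xS_z}\Big\rangle\le4\Big\langle\frac{c_p(R)}{R_xR_z}\Big\rangle\le C\langle c_p(R)\rangle\le C\langle\bar\psi_x\bar\psi_z\psi_y^2\rangle .$$
The last two inequalities use FKG and (c). With (16), this proves (20).

*Step 4: the order parameters of the two states are close.* We write $F_1\preceq F_2$ if, for every $\varepsilon>0$, one has $F_1\le h^{-\varepsilon}F_2$ for all sufficiently small $h$. We claim that
$$M-M'\preceq h^{1/33}.\tag{21}$$
We may assume $M-M'\ge h^{1/33}$.

Let $E$ now denote the coupling with $R\ge R'$ from (a). Let $\Pi$ be a product of two amplitudes, and let $\xi\ge0$ have a bounded second moment. Splitting according to whether $\Pi\le h^{-\varepsilon}$, and using the moment bounds, gives
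$$E[\Pi\,\xi]\preceq E\xi+h.\tag{22}$$

Taking $\xi=R_0^2-R_0'^2$ and using (18), we find $\langle R_0^4\rangle-\langle R_0^4\rangle'\preceq\Theta$. Now subtract the identities (4) with $n=0$ in the two states. Since $hM\ge h'M'$, this gives $\Delta_1\preceq\Theta$.

Let $c$ and $c'$ be the conditional means of $\cos(\phi_x-\phi_y)$ in the two states, so that $0\le c'\le c\le1$ under $E$. With $\xi=c$, (22) gives $G_{xy}\preceq A_{xy}+h$. The term $h$ can be dropped, because $G_{xy}\ge M^2\ge h^{2/33}$. Dividing (20) by $(A_{yx}A_{yz})^2$, we obtain for neighbours $x,z$
$$\Big|\frac{A'_{yx}}{A_{yx}}-\frac{A'_{yz}}{A_{yz}}\Big|\preceq\frac{\Theta^{1/2}}{M^2}.$$
The ratio $A'_{yx}/A_{yx}$ equals 1 at $x=y$. Summing along a path, we get for $x,y\in[-n,n]^d$
$$A_{xy}-A'_{xy}\preceq n\,\Theta^{1/2}\,G_{xy}/M^2 .$$
Here we also used $A_{xy}\le CG_{xy}$, which follows from FKG and (c).

To restore the amplitudes, write
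$$G_{xy}-G'_{xy}=E\big[(R_xR_y-R'_xR'_y)\,c\big]+E\big[R'_xR'_y(c-c')\big].$$
The first term is at most $C\Delta^{1/2}$, since $(R-R')^2\le R^2-R'^2$. The second is estimated by (22), with $E(c-c')=A_{xy}-A'_{xy}$. As $G_{xy}\ge M^2$, we conclude that
$$G_{xy}-G'_{xy}\preceq n\,\Theta^{1/2}\,G_{xy}/M^2.\tag{23}$$

Put $\Xi=M^2-M'^2$ and average (23) over $x,y\in[-n,n]^d$. By (13) and (15), the left side averages to at least $\Xi-C_2/n$, while $G_{xy}$ averages to at most $M^2+C_2/n$. Choosing $n=\lceil2C_2/\Xi\rceil$ gives
$$\Xi^2\preceq\Theta^{1/2}=(h/M)^{1/8}.$$
Since $\Xi\ge M(M-M')$, we get $(M-M')^{16}M^{17}\preceq h$. This proves (21).

*Step 5: conclusion.* By (17), $\partial_h\langle R_0^2\rangle\le2M^2/h$, so $\Delta\le2M^2$. We use this bound when $M\le h^{1/9}$ and (18) otherwise, and obtain $\Delta\preceq h^{2/9}$. Now let $N\to\infty$, and sum this estimate and (21) over the fields $h,h/2,h/4,\ldots$ The result is
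$$0\le M(T,h)-M(T,0)\le Ch^{1/34},\qquad0\le\rho(T,h)-\rho(T,0)\le Ch^{1/34}.$$

By (6), (15) and (17), the derivatives of $\langle X_0\rangle$ and $\langle R_0^2\rangle$ with respect to $a$, $\lambda$ and $h$ are bounded by $C/h$, uniformly in $N$. Take two points $(T,h)$ at distance $r\le1$, and put $h_0=r^{34/35}$. Raising each field to $\max(h,h_0)$ changes $M$ and $\rho$ by at most $Ch_0^{1/34}$. Moving between the two new points changes them by at most $Cr/h_0$. Both errors are of order $r^{1/35}$.

Continuity implies $M(T_c,0)=0$, and (3) follows. ∎

These results agree with the simulations of Bittner and Janke [4], who saw no first order signal at $\kappa=1$ down to the softest amplitudes they examined. They also saw the boundary of the first order region move towards larger $\kappa$ as the amplitude softens. Theorem 1 shows that this region comes arbitrarily close to $\kappa=1$, and Theorem 2 shows that it never reaches it.

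The origin of the jump is the sign of the term $\frac{1-\kappa}2\log R^2$ in the potential. For $\kappa<1$ it is concave in $R^2$. After averaging over gaussian fluctuations it acts as a negative quartic coupling, which competes with $\lambda$ as in (10). For $\kappa\ge1$ the potential is convex in $R^2$, and a larger amplitude can only suppress the walks that carry transverse correlations. An ordered state with a distinctly larger amplitude than a nearby state would then violate the Ward identity.

Several questions remain open. The exponents in (3) amount to $\beta\ge1/35$ and $\delta\le34$, if these critical exponents exist, and are far from the numerical values $\beta\approx0.35$ and $\delta\approx4.8$. Theorem 1 gives a jump of $M$ but does not show that $M$ is exactly zero above $T_*$. We have not treated $d=2$, the fixed length limit $\sigma=\infty$, or a fluctuating gauge field.

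To summarise, in $d\ge3$ a criterion of the form proposed in [1] holds for every $0\le\kappa<1$ and for no $\kappa\ge1$. Its constant is asymptotically $(1-\kappa)/(16\Gamma_0^2)$ as $\kappa\to1$, in the sense described above. For the GL model with its true Jacobian, the order parameter and the mean square amplitude obey a power law modulus of continuity at all temperatures, however large the superfluid density.
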